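\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\an}{\mathrm{an}}
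\newcommand{\on}{\text{ on }}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Ger}{Ger}
\DeclareMathOperator{\Cou}{Cou}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}

\title{Cousin complexes of regular schemes in the cdh topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gersten's conjecture fails for ramified regular local rings. We show how to repair it by passing from the Zariski topology to the cdh topology. On every regular excellent scheme, the Gersten complexes of Milnor $K$-theory and of algebraic $K$-theory with arbitrary finite coefficients compute the cdh cohomology of the corresponding $K$-sheaves. In particular, Bloch's formula holds integrally on all such schemes. For integral algebraic $K$-theory we prove the same statement up to an explicit term that comes from valuation rings of mixed characteristic.

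The proofs need no smooth structure morphism, and no resolution of singularities in positive or mixed characteristic. They rest on a slicing theorem for twisted polydiscs, which replaces the usual presentation lemmas.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Gersten complexes and ramification}

Let $X$ be a regular scheme. The Cousin complex of its algebraic $K$-theory in degree $n$ is the Gersten complex
\begin{equation}\label{eq:ger}
\Ger(X,K_n)\colon\quad
\bigoplus_{x\in X^{(0)}}K_n(k(x))\to\bigoplus_{x\in X^{(1)}}K_{n-1}(k(x))\to\dots\to\bigoplus_{x\in X^{(n)}}K_0(k(x)).
\end{equation}
There are analogous complexes with finite coefficients and, when $X$ is excellent, for Milnor $K$-theory \cite{Kato,Rost}. Gersten \cite{Gersten} conjectured that \eqref{eq:ger} resolves the Zariski sheaf associated with $K_n$. The main use of such a resolution is to express the cohomology of \eqref{eq:ger} as sheaf cohomology, which has products and arbitrary pullbacks. In top degree this is Bloch's formula for the Chow group $\CH^n(X)$.

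For schemes over a field, the conjecture is a theorem of Quillen \cite{Quillen} and Panin \cite{Panin}, and its analog for Milnor $K$-theory is due to Kerz \cite{Kerz}. Gillet and Levine \cite{Gillet,GilletLevine} proved it with finite coefficients for smooth schemes over a discrete valuation ring. Druzhinin, Kolderup and {\O}stv{\ae}r \cite{DKO} treated all motivic spectra over a finite dimensional base $B$. They showed that Cousin complexes of essentially smooth local $B$-schemes have no cohomology above degree $\dim B$. All these arguments move supports along the fibers of a smooth morphism. They give no information about a regular local ring $(R,\fm)$ of mixed characteristic $(0,p)$ that is not smooth over anything smaller, as can happen when $p\in\fm^2$.

For such rings the conjecture is false. Feld \cite{Feld} found a two-dimensional complete counterexample with finite coefficients, and integral counterexamples in degrees three and five appear in \cite{OpenAI}. This leaves the question of what the Gersten complex of a general regular scheme computes.

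\subsection{Gersten complexes in the cdh topology}

Our answer is that it computes cdh cohomology. The local rings of the cdh topology are the henselian valuation rings.

\subsubsection{Milnor $K$-theory}
Let $\cK^M_n$ be the cdh sheaf of symbols in $n$ units, modulo the combinations of symbols that vanish in the Milnor $K$-group of every residue field. Its stalk at a henselian valuation ring $V$ is the subgroup of $K^M_n(\Frac V)$ generated by symbols in units of $V$.

\begin{theorem}[Theorem \ref{th:milnor}]\label{th:A}
For every regular excellent scheme $X$ and all $i,n\geq0$, there is a canonical isomorphism
\[
H^i_{\cdh}(X,\cK^M_n)\cong H^i(\Ger(X,K^M_n)).
\]
In particular, $\CH^n(X)\cong H^n_{\cdh}(X,\cK^M_n)$.
\end{theorem}

\subsubsection{Algebraic $K$-theory}
Let $\cK_n$ and $\cK_n(\Z/m)$ be the cdh sheaves associated with $K_n(-)$ and $K_n(-;\Z/m)$. In the next theorem $m$ may be divisible by residue characteristics of $X$, so the theorem applies to the ring in \cite{Feld}.

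\begin{theorem}[Theorem \ref{th:quillen}]\label{th:B}
For every regular scheme $X$, all $i,n\geq0$, and every $m\geq1$, there is a canonical isomorphism
\[
H^i_{\cdh}(X,\cK_n(\Z/m))\cong H^i(\Ger(X,K_n(-;\Z/m))).
\]
\end{theorem}

For integral coefficients, we show that the kernels of the maps $K_n(V)\to K_n(\Frac V)$ are the stalks of a subsheaf $\cN_n\subset\cK_n$.

\begin{theorem}[Theorem \ref{th:quillen}]\label{th:C}
For every regular scheme $X$ there is a long exact sequence
\[
\dots\to H^{i-2}_{\cdh}(X,\cN_{n-1})\to H^i_{\cdh}(X,\cK_n/\cN_n)\to H^i(\Ger(X,K_n))\to H^{i-1}_{\cdh}(X,\cN_{n-1})\to\cdots.
\]
\end{theorem}

Thus Gersten injectivity for henselian valuation rings implies the integral form of Theorem \ref{th:B} for all regular schemes. This injectivity is known for valuation rings containing a field \cite{KM}. In mixed characteristic we prove it only with finite coefficients. The integral case, which includes Gersten's conjecture for discrete valuation rings, remains open.

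For smooth varieties over a perfect field, statements of this kind follow from the Zariski resolution and the comparison of Zariski and cdh cohomology in \cite{SV}, which assumes resolution of singularities, or in \cite{Kelly}, which inverts the characteristic. The closest work in the ramified case is that of Chen and Ding \cite{ChenDing}. They compare absolute and Borel--Moore motivic cohomology and prove that the Chow groups of regular local rings essentially of finite type over $\Z$ vanish in positive codimension, assuming the recently announced resolution of singularities. We do not use that announcement.

\subsection{Pullbacks and purity}

Theorem \ref{th:A} equips the cohomology of Gersten complexes with products and with pullbacks along arbitrary morphisms of regular schemes. It also gives a purity theorem for unramified classes, see Corollary \ref{cor:purity}. The following consequence of the proof of Theorem \ref{th:C} needs no hypothesis on $\cN_n$.

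\begin{theorem}[Theorem \ref{th:coniveau}]
The coniveau filtration on the integral groups $K_q$ is preserved by pullback along every morphism of regular schemes.
\end{theorem}

For $K_0\otimes\Q$ this follows from the work of Gillet and Soul\'e \cite{GSAdams}. Our comparison of filtrations is modelled on \cite{GSFilt}.

\subsection{Twisted polydiscs}

To prove these theorems we compute cdh cohomology with support at the closed point of a regular local ring $R$. This local cohomology is governed by the link of the closed point, a compact space of real valuations of $R$. If $R$ contains a field, the link is covered by Berkovich polydiscs, and a polydisc can be studied by fibering it in discs, as in \cite{vdP}. If $R$ is ramified, the corresponding pieces have no coordinate projections. Their rings of functions resemble polynomial rings only up to a fixed relative error. We call them \emph{twisted polydiscs}.

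Our main technical result, Theorem \ref{th:slicing}, provides a family of closed subsets of a twisted polydisc that are twisted polydiscs of one dimension less. These \emph{slices} detect the vanishing of sheaf cohomology, as the fibers of a projection would. We construct them by lifting MacLane's key polynomials one after another. Each lift loses some precision, and the total loss is controlled by the capacity of the disc reached.

The comparison up to relative error goes back to the close local fields of Krasner and Deligne \cite{Deligne}. For perfectoid rings there are canonical comparisons of valuation spaces \cite{Kedlaya,Perfectoid}. We avoid perfectoid covers, since they lose $p$-torsion information. Graded reductions are due to Temkin \cite{TemkinGraded}. The description of local cohomology by a sheaf on the link is close to constructions in the theory of Berkovich motives \cite{BerkMot}.

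\subsection{Notation}

Schemes are quasi-compact and quasi-separated. Regular schemes are noetherian of finite dimension. We regard complexes of abelian groups as spectra and write $H^i=\pi_{-i}$. Seminorms are non-archimedean and submultiplicative. A graded field is a nonzero graded ring whose nonzero homogeneous elements are invertible.

\begin{center}
\begin{tabular}{l|l}
$X^{(c)}$, $X_{(x)}$ & points of codimension $c$, local scheme at $x$\\
$\cF(X\on Z)$, $\cF_x$ & $\fib(\cF(X)\to\cF(X-Z))$, and $\cF(X_{(x)}\on x)$\\
$KH$, $G$ & homotopy $K$-theory, $K$-theory of coherent modules\\
$\cL(T,I)$, $\Psi\cF(T,I)$ & link of an ideal, and its cohomology\\
$\cM(A)$ & multiplicative seminorms bounded by the seminorm of $A$\\
$\widetilde A$, $\widetilde a$ & graded reduction of $A$, class of $a$ in degree $\|a\|$
\end{tabular}
\end{center}

\section{Excisive sheaves and links}\label{sec:links}

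In this section we recall the facts about the cdh topology that we need, and we express local cohomology through a sheaf on the link.

\subsection{Excisive sheaves}

By a \emph{cdh sheaf} we mean a sheaf of spectra for the cdh topology on schemes of finite type over $\Z$, extended to all schemes by continuity. The extension satisfies Nisnevich descent and takes abstract blow-up squares to cartesian squares. Its values on henselian valuation rings are the stalks of the sheaf. A noetherian scheme of dimension $d$ has cdh cohomological dimension at most $d$. We refer to \cite{EHIK} for these facts. A sheaf $\mathcal A$ of abelian groups is identified with the cdh sheaf $R\Gamma_{\cdh}(-,\mathcal A)$.

\begin{lemma}\label{lm:nil}
Let $P$ be a functor from rings to abelian groups that preserves filtered colimits. Then the subfunctor of classes that vanish on every residue field also preserves filtered colimits.
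\end{lemma}

\begin{proof}
A residue field of $A$ is a filtered colimit of rings $(A/J)[1/f]$ with $J$ finitely generated. Hence the set of points where a class does not vanish is compact in the constructible topology. Suppose that $A=\varinjlim A_i$ and that $\alpha\in P(A_0)$ vanishes on all residue fields of $A$. Then the nonvanishing sets of $\alpha$ in the spaces $\Spec A_i$ have empty inverse limit, so one of them is empty.
\end{proof}

\begin{definition}
A cdh sheaf $\cF$ is \emph{excisive} if
$\cF(V)\simeq\cF(V_\fp)\times_{\cF(k(\fp))}\cF(V/\fp)$
for every henselian valuation ring $V$ and every prime $\fp\subset V$.
\end{definition}

All four rings here are henselian valuation rings. By \cite[Theorem 3.3.4]{EHIK}, an excisive sheaf satisfies Milnor excision. We use this in the following form: if a localization $A\to B$ maps an ideal $J$ isomorphically onto an ideal of $B$, then $\cF(A)\simeq\cF(B)\times_{\cF(B/J)}\cF(A/J)$. The functors $KH$ and $KH/m$ are excisive cdh sheaves \cite{Weibel,Cisinski}.

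\subsection{Cousin complexes}

Let $\cF$ be a Zariski sheaf of spectra on a regular scheme $X$. Its Cousin complex $\Cou(X,\cF)$ has the term $\bigoplus_{x\in X^{(c)}}H^c(\cF_x)$ in degree $c$. It is a row of the first page of the coniveau spectral sequence, compare \cite[\S3.1]{DKO}, and it is natural in $\cF$. By d\'evissage, $\Cou(X,K[-n])=\Ger(X,K_n)$.

We say that $\cF$ is \emph{Cohen--Macaulay} on $X$ if $\cF_x$ is concentrated in cohomological degree $c$ for every $x\in X^{(c)}$. In that case the spectral sequence has a single row, and
\begin{equation}\label{eq:CM}
H^i(\cF(X))\cong H^i(\Cou(X,\cF)).
\end{equation}

\subsection{Links}

For a finitely presented closed subscheme $Z\subset X$ and a cdh sheaf $\cF$, define
\[
\Psi\cF(X,Z)=\cF(X-Z)\sqcup_{\cF(X)}\cF(Z),
\]
so that there is a fiber sequence
\begin{equation}\label{eq:psi}
\cF(X\on Z)\to\cF(Z)\to\Psi\cF(X,Z).
\end{equation}
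We use the same notation for a ring $T$ with a finitely generated ideal $I$. For a valuation ring $V$ of rank one, $\Psi\cF(V)$ stands for $\Psi\cF(V,\varpi)$, where $\varpi$ is any nonzero nonunit.

The \emph{link} $\cL(T,I)$ is the compact Hausdorff space of multiplicative seminorms on $T$ that are bounded by $1$ and satisfy $\max_{f\in I}|f|=1/2$. A point $x$ of the link determines a valuation ring $V_x$ of rank one in the residue field $\kappa(x)$ of its kernel.

\begin{proposition}\label{pr:link}
Let $T$ be a ring of finite valuative dimension, $I\subset T$ a finitely generated ideal, and $\cF$ an excisive sheaf. There is a hypercomplete sheaf of spectra $\cF^{\an}$ on $\cL(T,I)$, natural in $\cF$, with the following properties.
\begin{enumerate}
\item Its spectrum of global sections is $\Psi\cF(T,I)$.
\item Its stalk at $x$ is $\Psi\cF(V_x^h)$.
\item Let $T'$ be a $T$-algebra of finite valuative dimension. Suppose that $\Spec T'\to\Spec T$ is injective, with trivial residue field extensions, away from $V(I)$. Then $\cF^{\an}$ restricts to the corresponding sheaf on the closed subset $\cL(T',IT')$.
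\end{enumerate}
The space $\cL(T,I)$ has finite cohomological dimension.
\end{proposition}

\begin{proof}
Let $X'$ run through the blow-ups of $\Spec T$ in finitely generated ideals containing a power of $I$. Let $Z'\subset X'$ be the preimage of $V(I)$, and put $\mathfrak Z=\varprojlim|Z'|$. We recall the structure of this spectral space from \cite[0.8.7, II.2--3]{FK}. At a point of $\mathfrak Z$, let $O$ be the colimit of the local rings of the $X'$. Then $IO=\varpi O$ for a nonzerodivisor $\varpi$, the ideal $J=\bigcap_n\varpi^nO$ is the maximal ideal of $O[1/\varpi]$, and $V=O/J$ is a valuation ring in which $\fp=\sqrt{\varpi V}$ has height one. Passing from $V$ to $V_\fp$ defines a continuous map $q\colon\mathfrak Z\to\cL(T,I)$. Each fiber of $q$ is an intersection of quasi-compact open subsets and has a generic point. The dimension of $\mathfrak Z$ is finite, so sheaves of spectra on $\mathfrak Z$ and on the fibers of $q$ are hypercomplete \cite[Theorem 3.12]{CM}.

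The Zariski sheaf $U\mapsto\Psi\cF(U,U\cap Z')$ on $X'$ is supported on $Z'$. By descent for blow-ups, these sheaves are compatible with direct images. They therefore define a sheaf $\Psi\cF$ on $\mathfrak Z$ with global sections $\Psi\cF(T,I)$. Its stalks are
\[
\Psi\cF(O,\varpi)\simeq\Psi\cF(V,\varpi)\simeq\Psi\cF(V_\fp)\simeq\Psi\cF(V_\fp^h),
\]
by Milnor excision for $J$, Milnor excision for $\fp$, and Nisnevich excision. Hence the restriction of $\Psi\cF$ to a fiber of $q$ is the direct image of its stalk at the generic point. It follows that $\cF^{\an}=q_*\Psi\cF$ satisfies (1) and (2). The restriction map in (3) is an equivalence on stalks by (2). Finally, the same argument on fibers gives $Rq_*q^*\mathcal A=\mathcal A$ for an abelian sheaf $\mathcal A$, which bounds the cohomological dimension.
\end{proof}

\section{Twisted polydiscs}\label{sec:twisted}

This section proves the slicing theorem. It is independent of $K$-theory.

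\subsection{Matchings}

A \emph{filtration} of a ring $A$ is an increasing exhaustive family of additive subgroups $A_s$, $s\in\mathbb R_{>0}$, with $1\in A_1$ and $A_sA_t\subset A_{st}$. For $v>1$ we form the graded ring
\[
\gr^vA=\bigoplus_{s>0}A_s/A_{s/v}.
\]
For $w\geq1$, let $\epsilon_w$ be the class of $1$ in degree $w$. A seminormed ring is filtered by its closed balls. Its \emph{graded reduction} $\widetilde A=\bigoplus_sA_s/A_{<s}$ is the quotient of $\gr^vA$ by the nil ideal generated by the $\epsilon_w$ with $w>1$. We call $A$ \emph{valued} if its seminorm is multiplicative. This holds if and only if $\widetilde A$ is a domain.

\begin{definition}
A \emph{matching of precision $u>1$} between filtered rings $A$ and $B$ is a compatible family of isomorphisms of graded rings $\gr^vA\cong\gr^vB$, for $1<v<u$, that preserve every $\epsilon_w$.
\end{definition}

A matching of seminormed rings identifies their graded reductions. In particular, a seminormed ring matched with a valued ring is valued.

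\begin{lemma}\label{lm:saturate}
A matching of filtered rings induces a matching of the same precision for the seminorms $\|a\|=\inf\{s:a\in A_s\}$.
\end{lemma}

\begin{proof}
The closed balls are $A'_s=\bigcap_{t>s}A_t$. Given $v<u$, choose $w>1$ with $v'=w^2v<u$. Then $A'_s/A'_{s/v}$ is a subquotient of $(\gr^{v'}A)_{ws}=A_{ws}/A_{s/(wv)}$. For $t=s$ or $t=s/v$, the image of $A'_t$ in this group is the intersection of the images of multiplication by $\epsilon_{ws/t'}$, for $t<t'\leq ws$. The matching therefore identifies these subquotients for $A$ and $B$. The identification does not depend on $w$. It respects products, since a product of classes of degrees $s$ and $t$ can be computed in $(\gr^{v'}A)_{w^2st}=A_{w^2st}/A_{st/v}$.
\end{proof}

\begin{lemma}\label{lm:operations}
Let $A$ and $B$ be valued rings with a matching of precision $u$.
\begin{enumerate}
\item The rings $A[z]$ and $B[z]$, with the Gauss seminorms of a given radius, are matched with precision $u$.
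\item Let $a\in A$ and $b\in B$ have seminorm $s>0$, and suppose that their classes in degree $s$ correspond in $\gr^v$ for some $v<u$. Then $A/a$ and $B/b$, with the quotient seminorms, are matched with precision $v$.
\item Let $S\subset A$ and $S'\subset B$ be multiplicative sets of elements of nonzero seminorm that have the same set of reductions. Then $S^{-1}A$ and $S'^{-1}B$ are matched with precision $u$.
\item Suppose that $A$ and $B$ carry decreasing chains of seminorms with compatible matchings of precision $u$. Then the infima of the two chains are matched with precision $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we have $\gr^v(A[z])=(\gr^vA)[z]$. For (2), multiplicativity gives $A_t\cap aA=aA_{t/s}$, so $\gr^v(A/a)=(\gr^vA)/(a)$ for the quotient filtration. Now apply Lemma \ref{lm:saturate}. For (3), the ring $\gr^v(S^{-1}A)$ is the localization of $\gr^vA$ at the classes of the elements of $S$. This localization depends only on their reductions, because $\gr^vA\to\widetilde A$ has nil kernel. For (4), filter each ring by the unions of the closed balls of a given radius. The functor $\gr^v$ commutes with this colimit, and Lemma \ref{lm:saturate} applies again.
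\end{proof}

\begin{definition}
A \emph{twisted polydisc of dimension $n$} consists of
\begin{enumerate}
\item a valued ring $A$ with elements $y_1,\dots,y_n\in A_1$, called coordinates,
\item a field $F$ with a nontrivial real valuation whose value group is countable, and
\item a matching of $A$ with $F[Y_1,\dots,Y_n]$, equipped with the Gauss norm, that takes $y_i$ to $Y_i$.
\end{enumerate}
We use the same name for the compact space $\cM(A)$. When $n=1$ we speak of a \emph{twisted line}.
\end{definition}

If $\widetilde a$ is a unit, then $|a|=\|a\|$ at every point of $\cM(A)$. Hence a twisted polydisc of dimension zero is a single point. By Lemma \ref{lm:operations}(2), the subset $\{y_i=0\}$ of a twisted polydisc is a twisted polydisc of dimension $n-1$.

\begin{example}\label{ex:regular}
Suppose that the nonzero values of the seminorms on $A$ and $B$ lie in $\lambda^\Z$, where $\lambda>1$. For $v<\lambda$, each graded piece of $\gr^v$ is zero or a graded piece of the reduction. So an isomorphism $\widetilde A\cong\widetilde B$ defines a matching of precision $\lambda$. This gives two examples.
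\begin{enumerate}
\item Let $(R,\fm,k)$ be a regular local ring with regular parameters $x_1,\dots,x_d$. Give $R[1/x_i]$ the norm $2^{-\mathrm{ord}_\fm}$. Since $\gr_\fm R$ is a polynomial ring, this is a twisted polydisc with $F=k(t)$ and coordinates $x_j/x_i$, $j\neq i$.
\item The ring $\Q[y_1,\dots,y_n]$ with the $p$-adic Gauss norm is a twisted polydisc with $F=\mathbb F_p(t)$.
\end{enumerate}
\end{example}

\subsection{Lifted discs}

Let $\xi$ be a multiplicative seminorm on $F[Y]$ bounded by the Gauss norm. Write $B_\xi$ for its graded reduction and $F_\xi$ for its valued residue field. The value group of $F_\xi$ is again countable. We use the following facts from the theory of key polynomials \cite{MacLane,Vaquie,Nart}.
\begin{itemize}
\item[(K1)] The ring $B_\xi$ is either a graded field $L_\xi$ or a polynomial ring $L_\xi[z]$ over a graded field, with $z$ homogeneous.
\item[(K2)] Let $P$ be a nonzero homogeneous prime of $B_\xi$, and let $\phi_P$ be a monic polynomial of least degree whose reduction lies in $P$. Put $s_P=\xi(\phi_P)$. Then $\widetilde\phi_P$ generates $P$, and $\xi(\sum a_i\phi_P^i)=\max\xi(a_i)s_P^i$ whenever $\deg a_i<\deg\phi_P$ for all $i$.
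\item[(K3)] For $0<s<s_P$, the formula $\xi_{P,s}(\sum a_i\phi_P^i)=\max\xi(a_i)s^i$ defines a multiplicative seminorm. Its graded reduction is the polynomial ring over $L_P=B_\xi/P$ in the class of $\phi_P$.
\end{itemize}
The formula shows that $\xi_{P,s}$ is the largest seminorm below $\xi$ whose value on $\phi_P$ is at most $s$.

Define the \emph{capacity} of $\xi$ by
\[
\rho(\xi)=\inf\{\xi(f)^{1/\deg f}:f\text{ monic and nonconstant}\}\in[0,1].
\]
It is monotone in $\xi$, and it equals $1$ for the Gauss norm. For monic $f$, the $\phi_P$-adic expansion of $f^{\deg\phi_P}$ has leading term $\phi_P^{\deg f}$. So (K2) gives $\rho(\xi)=s_P^{1/\deg\phi_P}$, and hence
\begin{equation}\label{eq:capacity}
\rho(\xi_{P,s})<\rho(\xi).
\end{equation}

Now fix a twisted polydisc $A$ of dimension $n\geq1$ and precision $u$. Take $Y=Y_1$, and put $u(\xi)=u^{(1+\rho(\xi))/2}$. Note that $u(\xi)\geq u^{1/2}$ for all $\xi$.

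\begin{definition}
A \emph{lifted disc} $\delta$ over $\xi$ is a seminorm $\|\cdot\|_\delta$ on $A$, together with a matching of precision $u(\xi)$ between $(A,\|\cdot\|_\delta)$ and the Gauss extension of $\xi$ to $F[Y_1,\dots,Y_n]$. We write $\delta'\leq\delta$ if $\xi'\leq\xi$, $\|\cdot\|_{\delta'}\leq\|\cdot\|_\delta$, and the two matchings commute with the induced maps on $\gr^v$. We require all lifted discs to lie below the given structure on $A$. Put $X_\delta=\cM(A,\|\cdot\|_\delta)$, a closed subset of $\cM(A)$.
\end{definition}

The graded reduction of $(A,\|\cdot\|_\delta)$ is $B_\xi[Y_2,\dots,Y_n]$. Let $S_\delta$ be the set of elements of $A$ whose reduction is a nonzero element of $B_\xi$. The \emph{slice} of $\delta$ is
\[
G_\delta=\{x\in X_\delta:|a(x)|=\|a\|_\delta\text{ for all }a\in S_\delta\}.
\]
For each $P$ as in (K2), choose $f_P\in A$ whose class in degree $s_P$ corresponds to that of $\phi_P$ in $\gr^{v}$, where $v=u^{1/3}$. Call $s$ \emph{admissible for $P$} if $u^{-1/3}s_P<s<s_P$ and no positive power of $s$ lies in $|F_\xi^\times|$. There are admissible radii arbitrarily close to $s_P$.

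\begin{lemma}\label{lm:discs}
Let $\delta$ be a lifted disc over $\xi$.
\begin{enumerate}
\item The slice $G_\delta=\cM(S_\delta^{-1}A)$ is a twisted polydisc with coordinates $y_2,\dots,y_n$ and field $F_\xi$. Either $|y_1|=1$ on all of $G_\delta$, or $|y_1|<1$ on all of $G_\delta$.
\item The complement $X_\delta-G_\delta$ is the disjoint union of the open subsets $\{|f_P|<s_P\}$ of $X_\delta$.
\item If $s$ is admissible for $P$, there is a lifted disc $\delta'\leq\delta$ over $\xi_{P,s}$ such that
\[
X_{\delta'}=X_\delta\cap\{|f_P|\leq s\},\qquad G_{\delta'}=X_\delta\cap\{|f_P|=s\}.
\]
\item Every nonempty chain of lifted discs $\delta_i$ has a lower bound $\delta_\infty$ with $\|\cdot\|_{\delta_\infty}=\inf_i\|\cdot\|_{\delta_i}$. In particular, $X_{\delta_\infty}=\bigcap_iX_{\delta_i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim in (1) is Lemma \ref{lm:operations}(3), since elements of seminorm zero do not contribute to $\gr^v$. If $\xi(Y_1)=1$, then $y_1\in S_\delta$ has seminorm $1$. Otherwise $\|y_1\|_\delta<1$.

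For $x\in X_\delta$, the reductions of the elements $a$ with $|a(x)|<\|a\|_\delta$ generate a homogeneous prime ideal. Its intersection with $B_\xi$ is zero precisely when $x\in G_\delta$. It equals $P$ precisely when $|f_P(x)|<s_P$, because $B_\xi/P$ is a graded field. This proves (2).

For (3), put $v=u(\xi_{P,s})$. By \eqref{eq:capacity} we have $v<u(\xi)$, so there is $f\in A$ that corresponds to $\phi_P$ in $\gr^v$. Adjoin a variable $z$ of radius $s$ on both sides, and divide by $f-z$ and $\phi_P-z$, respectively. On each side the quotient seminorm is the largest one below the given seminorm whose value on $f$, respectively $\phi_P$, is at most $s$. On the polynomial side this is the Gauss extension of $\xi_{P,s}$. Lemma \ref{lm:operations}(1),(2) thus gives a lifted disc $\delta'$ with $X_{\delta'}=X_\delta\cap\{|f|\leq s\}$. As $s$ is admissible, the only nonzero homogeneous prime of $B_{\xi_{P,s}}$ is generated by the class of $\phi_P$. So $G_{\delta'}=X_\delta\cap\{|f|=s\}$. Finally, $\|f-f_P\|_\delta\leq u^{-1/3}s_P<s$, so we may replace $f$ with $f_P$ in both descriptions.

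Part (4) follows from Lemma \ref{lm:operations}(4) and the monotonicity of $u(\xi)$.
\end{proof}

Write $D_{P,s}$ for the disc $X_{\delta'}$ in (3), and $\partial D_{P,s}$ for its slice. A \emph{core} of $X_\delta$ is a closed subset of the form
\[
C=X_\delta\cap\{|f_P|\geq s(P)\text{ for all }P\in\Sigma\},
\]
where $\Sigma$ is a finite set of primes and each $s(P)$ is admissible. By Lemma \ref{lm:discs}, the cores form a cofiltered family with intersection $G_\delta$, and
\begin{equation}\label{eq:core}
X_\delta=C\cup\coprod_{P\in\Sigma}D_{P,s(P)},\qquad C\cap D_{P,s(P)}=\partial D_{P,s(P)}.
\end{equation}

\subsection{The slicing theorem}

We use that the cohomology of a cofiltered intersection of closed subsets of a compact Hausdorff space is the colimit of their cohomology groups.

\begin{theorem}\label{th:slicing}
Let $A$ be a twisted polydisc of dimension $n\geq1$, and let $\cD$ be a bounded below complex of abelian sheaves on $\cM(A)$. If $H^{i-1}(G,\cD)=H^i(G,\cD)=0$ for every slice $G$, then $H^i(\cM(A),\cD)=0$.
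\end{theorem}

\begin{proof}
Suppose that $\alpha\in H^i(\cM(A),\cD)$ is nonzero. By Lemma \ref{lm:discs}(4) and Zorn's lemma, there is a minimal lifted disc $\delta$ such that $\alpha$ is nonzero on $X_\delta$. The class $\alpha$ vanishes on $G_\delta$, and hence on some core $C$. By minimality it vanishes on the discs in \eqref{eq:core}. These discs meet $C$ in slices, where $H^{i-1}$ is zero. The Mayer--Vietoris sequence of \eqref{eq:core} now shows that $\alpha$ vanishes on $X_\delta$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:slicing}
\leavevmode
\begin{enumerate}
\item A twisted line has cohomological dimension at most one.
\item Every finitely generated field of characteristic zero with a real valuation of residue characteristic $p>0$ is matched with a valued field of characteristic $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
The slices of a twisted line are points, which gives (1). Applied to a skyscraper sheaf, the theorem shows that every point of a twisted polydisc of positive dimension lies in a slice. By induction, every point $x$ is a twisted polydisc $\cM(A')$ of dimension zero, where $A'$ is a localization of $A$. Here $\gr^vA'=\gr^v\kappa(x)$, because all nonzero reductions are units. A field as in (2) has the form $\kappa(x)$ for a point $x$ of Example \ref{ex:regular}(2), after rescaling the valuation.
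\end{proof}

\section{Cohomology of the link of a regular local ring}\label{sec:criterion}

Let $(R,\fm,k)$ be a regular local ring with regular parameters $x_1,\dots,x_d$, where $d\geq1$. Its link $\cL=\cL(R,\fm)$ is covered by the closed subsets $\cL_i=\{|x_i|=1/2\}$. These are the twisted polydiscs of Example \ref{ex:regular}(1). Let $o_i$ be the origin of $\cL_i$. It corresponds to the discrete valuation ring $R/(x_j:j\neq i)$.

By a \emph{line in $\cL$} we mean a twisted line obtained from some $\cL_i$ by setting some coordinates equal to zero and slicing along others. Its ring is a localization of a quotient of $R[1/x_i]$.

\begin{definition}
A \emph{coefficient system} on $\cL$ consists of abelian sheaves $\cH_n$, abelian groups $M_n$, and maps $M_n\to H^0(\cL,\cH_n)$, for $n\in\Z$. In addition, each $f\in R$ acts by maps $\{f\}\colon\cH_{n-1}\to\cH_n$ over the locus $|f|\neq0$. These maps anticommute and satisfy $\{fg\}=\{f\}+\{g\}$ and $\{f\}\{-f\}=0$, and $\{-1\}$ acts compatibly on $M_*$. We extend the action to quotients by $\{f/g\}=\{f\}-\{g\}$. The system is \emph{pure} if the following conditions hold for all $n$.
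\begin{itemize}
\item[(P1)] For every line $X$ in $\cL$, restriction to its origin $o$ is an equivalence $R\Gamma(X,\cH_n)\simeq(\cH_n)_o$.
\item[(P2)] For every line $X$ in $\cL$ with coordinate $y$, the map
\[
(1,\{y\})\colon R\Gamma(X,\cH_n\oplus\cH_{n-1})\to R\Gamma(X\cap\{|y|=1\},\cH_n)
\]
is an equivalence.
\item[(P3)] The maps $(1,\{x_i\})\colon M_n\oplus M_{n-1}\to(\cH_n)_{o_i}$ are isomorphisms.
\end{itemize}
\end{definition}

\begin{proposition}\label{pr:criterion}
For a pure coefficient system, the fiber of $M_n\to R\Gamma(\cL,\cH_n)$ is $M_{n-d}[-d]$. The class corresponding to $\beta\in M_{n-d}$ is represented by the \v{C}ech cochain $\{x_1\}\cdots\{x_d\}\beta$ for the cover $(\cL_i)$.
\end{proposition}

\begin{proof}
For a nonempty set $I\subset\{1,\dots,d\}$, put $\cL_I=\bigcap_{i\in I}\cL_i$. Fix $i\in I$ and put $y_j=x_j/x_i$. Then $\cL_I$ is the subset of $\cL_i$ where $|y_l|=1$ for all $l\in I-\{i\}$. For $j\notin I$, let $\cD$ be the cone of the map of sheaves on $\cL_i$
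\[
(1,\{y_j\})\colon(\cH_n\oplus\cH_{n-1})|_{\cL_I}\to\cH_n|_{\cL_{I\cup\{j\}}},
\]
where both sides are extended by zero. Slice $\cL_i$ successively along all coordinates except $y_j$. By Lemma \ref{lm:discs}(1), each resulting line is contained in $\cL_I$ or disjoint from it. So $\cD$ is acyclic on that line, by (P2). Repeated application of Theorem \ref{th:slicing} shows that $\cD$ is acyclic on $\cL_i$.

The same argument with (P1) shows that restriction to $\{y_j=0\}$ does not change the cohomology of $\cH_n$ on $\cL_i$. Repeating it inside $\{y_j=0\}$, we obtain $R\Gamma(\cL_i,\cH_n)\simeq(\cH_n)_{o_i}$. Together with (P3), these equivalences give
\begin{equation}\label{eq:torus}
R\Gamma(\cL_I,\cH_n)\simeq\bigoplus_{J\subset I}\{x_J\}M_{n-|J|},\qquad\{x_J\}=\prod_{j\in J}\{x_j\}.
\end{equation}
Here we have passed from products of $\{x_i\}$ and the $\{y_j\}$ to products of the $\{x_j\}$. This is a triangular change of basis, because $\{x_j\}=\{y_j\}+\{x_i\}$ and $\{x_i\}\{x_i\}=\{x_i\}\{-1\}$.

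The decomposition \eqref{eq:torus} is compatible with restriction in $I$. So the \v{C}ech complex of the closed cover $(\cL_i)$, augmented by $M_n$ in the position $I=\emptyset$, is a direct sum over $J$. The summand indexed by $J$ is the total complex of the constant cube with value $M_{n-|J|}$ on the sets $I\supset J$. It is acyclic unless $J=\{1,\dots,d\}$.
\end{proof}

\section{The main result for Milnor $K$-theory}\label{sec:milnor}

We compute the sheaf $(\cK^M_n)^{\an}$, verify that it is pure, and identify the resulting Cousin complex with the Gersten complex.

\subsection{Symbols on valuation rings}

Let $L$ be a graded field with torsion-free grading group. Write $L_1$ for its component of trivial degree and $L^\times$ for its group of homogeneous units. Let $K_*(L)$ be the tensor algebra of $L^\times$ modulo the relations $\{a,-a\}=0$ for $a\in L^\times$ and $\{a,1-a\}=0$ for $a\in L_1-\{0,1\}$. If the degrees of $c_1,\dots,c_r$ form a basis of the grading group, then $K_*(L)$ is free over $K^M_*(L_1)$ on the products $\{c_J\}$, $J\subset\{1,\dots,r\}$; compare \cite[Chapter I, \S4]{BassTate}. Passing to colimits, we see that $K^M_*(L_1)\to K_*(L)$ is always injective. If $F$ is the fraction field of a valuation ring $(V,\fm)$, then a comparison of presentations gives
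\begin{equation}\label{eq:graded}
K^M_*(F)/(1+\fm)\cong K_*(\widetilde F),
\end{equation}
where we divide by the ideal generated by $1+\fm$.

Apply \eqref{eq:graded} to the localizations of $V$. It shows that a combination of unit symbols that vanishes in $K^M_n(F)$ vanishes on every residue field of $V$. By Lemma \ref{lm:nil}, the stalks of $\cK^M_n$ are therefore as described in the introduction.

\begin{lemma}\label{lm:milnorexc}
The sheaf $\cK^M_n$ is excisive. If $V$ is a henselian valuation ring of rank one with fraction field $F$, then $\Psi\cK^M_n(V)=K_n(\widetilde F)$.
\end{lemma}

\begin{proof}
Let $\mathfrak a\subset\fm$ be an ideal of a valuation ring $V$, let $0\neq x\in\fm$, and let $v\in1+x\mathfrak a$. Put $w=v+(1-v)/x$. Then $w\in1+\mathfrak a$ and $1-wx=v(1-x)$. The Steinberg relations for $x$ and $wx$ give
\begin{equation}\label{eq:symbol}
\{x,v\}=-\{w,v(1-x)\},
\end{equation}
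and both entries on the right are units.

Now let $V$ be henselian and $\fp$ a prime. The maps $\cK^M_n(V)\to\cK^M_n(V/\fp)$ and $\cK^M_n(V_\fp)\to K^M_n(k(\fp))$ are surjective, so excision means that their kernels agree as subgroups of $K^M_n(F)$. The second kernel is generated by the symbols $\{v,a_2,\dots,a_n\}$ with $v\in1+\fp$ and $a_i\in V-\fp$. Since $\fp=a_i\fp$, we can use \eqref{eq:symbol} with $\mathfrak a=\fp$ to remove the nonunit entries one at a time, keeping an entry in $1+\fp$. So the kernels agree.

If $V$ has rank one, then $\Psi\cK^M_n(V)$ is the quotient of $K^M_n(F)$ by the unit symbols with an entry in $1+\fm$. Consider $\{1-y,x\}$ with $0\neq y\in\fm$ and $x\in F^\times$. After multiplying $x$ by a power of $y$, we may assume $|y|<|x|\leq1$. Then $x$ is a unit, or \eqref{eq:symbol} applies with $\mathfrak a=\fm$. By induction, these unit symbols generate the whole ideal in \eqref{eq:graded}.
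\end{proof}

Return to the regular local ring $R$ of Section \ref{sec:criterion}. By Proposition \ref{pr:link}, $\cH_n=(\cK^M_n)^{\an}$ is a sheaf of abelian groups on $\cL$, with stalk $K_n(\widetilde{\kappa(x)})$ at $x$. A symbol defines a section wherever its entries do not vanish. With $M_n=K^M_n(k)$ we obtain a coefficient system.

\subsection{Symbols on a twisted line}

Let $L(z)$ be the graded fraction field of $L[z]$. For a nonzero homogeneous prime $P=(\pi)$ with residue graded field $L_P$, the rule $\pi^ja\mapsto w^j\bar a$, for $a$ prime to $P$, defines a map
\[
\sigma_P\colon K_n(L(z))\to K_n(L_P)\oplus\{w\}K_{n-1}(L_P).
\]
Here $w$ is a new generator. We write $\partial_P$ for the second component.

\begin{lemma}\label{lm:milnorseq}
The following sequence is exact:
\[
0\to K_n(L)\to K_n(L(z))\xrightarrow{(\partial_P)}\bigoplus_PK_{n-1}(L_P)\to0.
\]
\end{lemma}

\begin{proof}
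We may assume that the grading group $\Gamma$ of $L$ is finitely generated. It suffices to show that the residues at the primes $P\neq(z)$ are jointly surjective, with kernel $K_n(L)\oplus\{z\}K_{n-1}(L)$. If $\deg z$ has infinite order modulo $\Gamma$, there are no such primes and the claim is clear.

Otherwise, let $e$ be the order, and choose $c\in L^\times$ such that $t=z^e/c$ has trivial degree. Then $L(z)_1=L_1(t)$, and the primes $P\neq(z)$ correspond to the maximal ideals of $L_1[t^{\pm1}]$. Choose homogeneous units $c_1,\dots,c_r$ of $L[z^{\pm1}]$ whose degrees form a basis of its grading group. The products $\{c_J\}$ are a basis of $K_*(L(z))$ over $K^M_*(L_1(t))$, and of $K_*(L_P)$ over $K^M_*((L_P)_1)$. By Milnor's sequence for $L_1(t)$ \cite[Theorem 2.3]{Milnor}, the residues are jointly surjective, and their kernel is free over $K^M_*(L_1)$ on the products of distinct elements among $\{t\},\{c_1\},\dots,\{c_r\}$. The elements $t,c_1,\dots,c_r$ form a basis of $(L^\times\times z^\Z)/L_1^\times$. Hence this kernel is $K_*(L)\oplus\{z\}K_*(L)$.
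\end{proof}

\begin{proposition}\label{pr:milnorpure}
The coefficient system $\cH_n=(\cK^M_n)^{\an}$, $M_n=K^M_n(k)$, is pure.
\end{proposition}

\begin{proof}
Condition (P3) is immediate from \eqref{eq:graded}. Fix a line $X=\cM(A)$ in $\cL$, and a lifted disc $\delta$ in it over $\xi$. The slice $G_\delta$ is a single point, whose graded residue field is the graded fraction field of $B_\xi$. Symbols in elements with unit reduction define an injective map $K_n(L_\xi)\to H^0(X_\delta,\cH_n)$. We call the sections in its image \emph{constant}. We claim that
\begin{equation}\label{eq:claim}
K_n(L_\xi)\simeq R\Gamma(X_\delta,\cH_n).
\end{equation}

We first record how germs spread out. A germ $\omega$ at $G_\delta$ extends to a core. If $\widetilde a=\widetilde f_P^{\,j}\widetilde b$ with $\widetilde b\notin P$, then $a$ and $f_P^jb$ have the same reduction at the point $\partial D_{P,s}$, for admissible $s$ close to $s_P$. So the value of $\omega$ at that point is $\sigma_P\omega$, with $w=f_P$. The values of the constant sections of $D_{P,s}$ form the summand $K_n(L_P)$.

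Suppose that the cone of \eqref{eq:claim} has a nonzero cohomology class $\alpha$. By Corollary \ref{cor:slicing}(1), its degree is $0$ or $1$. In the situation of Lemma \ref{lm:discs}(4) we have $L_{\xi_\infty}=\varinjlim L_{\xi_i}$, since an inequality $\|ab-1\|<1$ that holds in the limit holds at some stage. By Zorn's lemma, after replacing $\delta$ with a smaller lifted disc, we may assume that $\alpha\neq0$ restricts to zero for every $D_{P,s}$. If $B_\xi$ is a graded field, then $X_\delta$ is a point and \eqref{eq:claim} is trivial. So assume that $B_\xi=L_\xi[z]$.

In degree $0$, the class $\alpha$ is represented by a section $\gamma$ that is constant on every $D_{P,s}$. Its germ at $G_\delta$ therefore has no residues. By Lemma \ref{lm:milnorseq}, we can subtract a constant section to make this germ zero. Then $\gamma$ vanishes on a core. On each disc in \eqref{eq:core} it is constant and vanishes at the boundary point, so it is zero. Thus $\alpha=0$.

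In degree $1$, the class $\alpha$ vanishes on a core $C$ and on the discs in \eqref{eq:core}. So it is the Mayer--Vietoris boundary of germs $\gamma_P$ at the points $\partial D_{P,s(P)}$, $P\in\Sigma$. Each $\gamma_P$ is a sum of symbols in $f_P$ and in elements whose reductions are prime to $P$. These symbols are defined on the whole annulus $s(P)\leq|f_P|<s_P$. Hence $\alpha$ remains the boundary of the same symbols when we increase the radii. We may also enlarge $\Sigma$, putting $\gamma_P=0$ at the new primes. By Lemma \ref{lm:milnorseq}, choose a germ $\omega$ at $G_\delta$ whose residue at $P$ is the $\{f_P\}$-component of $\gamma_P$ for $P\in\Sigma$, and is zero for all other $P$. Shrink $C$ so that $\omega$ extends to $C$ with boundary values $\sigma_P\omega$. Then $\gamma_P-\sigma_P\omega$ extends to a constant section of $D_{P,s(P)}$. So $\alpha=0$ again, and \eqref{eq:claim} is proved.

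For $X$ itself, \eqref{eq:claim} is (P1), since the graded residue field of the origin is $L=\widetilde F$. For (P2), let $X^\circ=X\cap\{|y|=1\}$. By Corollary \ref{cor:slicing}(1), the group $H^1(X^\circ,\cH_n)$ is a quotient of $H^1(X,\cH_n)=0$, and the higher groups vanish. By \eqref{eq:claim}, a section on $X^\circ$ is constant on the discs $D_{P,s}$ with $P\neq(Y)$. As in the argument in degree $0$, it is determined by its germ in $K_n(L(Y))$, and this germ has no residues away from $(Y)$. Hence $H^0(X^\circ,\cH_n)=K_n(L)\oplus\{y\}K_{n-1}(L)$.
\end{proof}

\subsection{Comparison with the Gersten complex}

\begin{theorem}\label{th:milnor}
The cdh sheaf $\cK^M_n$ is Cohen--Macaulay on every regular scheme $X$. If $X$ is excellent, there is a canonical isomorphism of complexes $\Cou(X,\cK^M_n)\cong\Ger(X,K^M_n)$, and hence $H^i_{\cdh}(X,\cK^M_n)\cong H^i(\Ger(X,K^M_n))$.
\end{theorem}

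\begin{proof}
Let $x\in X^{(d)}$ with $d\geq1$, and let $R$ be its local ring. By \eqref{eq:psi} and Propositions \ref{pr:link}, \ref{pr:criterion} and \ref{pr:milnorpure}, we have
\begin{equation}\label{eq:localmilnor}
(\cK^M_n)_x\simeq K^M_{n-d}(k(x))[-d].
\end{equation}
For $d=0$ this is trivial. This proves the first claim. Under \eqref{eq:localmilnor}, a symbol $\{\bar u_1,\dots,\bar u_{n-d}\}$ corresponds to the \v{C}ech class of $\{x_1,\dots,x_d,u_1,\dots,u_{n-d}\}$ for the cover of the punctured spectrum by the sets $x_i\neq0$.

For the second claim we may assume that $X$ is connected. The Gersten complex is defined on all excellent schemes, and it has \'etale pullbacks and proper pushforwards \cite{Kato}, \cite[\S49]{EKM}. Let $\pi\colon X'\to X$ be a blow-up in a nonzero ideal. The terms of $\Ger(-,K^M_n)$ are acyclic sheaves on the small Nisnevich site of $X'$, and a unit symbol is a cocycle of degree zero. Pushforward along $\pi$ preserves the grading by codimension, by the dimension formula. We obtain maps
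\[
R\Gamma_{\mathrm{Nis}}(\pi^{-1}(-),\cK^M_n)\to\Ger(\pi^{-1}(-),K^M_n)\xrightarrow{\pi_*}\Ger(-,K^M_n)
\]
in the derived category of Zariski sheaves on $X$, where on the left we use the Nisnevich sheaf of the same presheaf of symbols. These composites are compatible with further blow-ups, because birational pushforward is the identity in degree zero.

In the colimit over all $X'$, Nisnevich and cdh cohomology agree. Indeed, both define bounded below complexes of sheaves on the Riemann--Zariski space $\varprojlim X'$. Their stalks are the Nisnevich and cdh cohomology of valuation rings. These coincide, since the henselian local rings of an \'etale scheme over a valuation ring are valuation rings.

Taking Cousin complexes and passing to the colimit, we obtain a map of complexes
\[
\Cou(X,\cK^M_n)\to\Ger(X,K^M_n).
\]
The \v{C}ech class above is already defined in the Zariski topology of $X_{(x)}$. So its image is the iterated residue of the symbol along $x_1,\dots,x_d$, which is $\pm\{\bar u_1,\dots,\bar u_{n-d}\}$ with a sign depending only on $n$ and $d$. By \eqref{eq:localmilnor}, the map is an isomorphism. The last claim follows from \eqref{eq:CM}.
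\end{proof}

\section{The main results for algebraic $K$-theory}\label{sec:quillen}

Throughout this section, $E$ denotes $KH$ or $KH/m$. On regular schemes, and on valuation rings \cite{KM}, we have $K\simeq KH$.

\subsection{$K$-theory of a twisted line}

\begin{lemma}\label{lm:devissage}
Let $c$ be a nonzerodivisor in a ring $T$. Assume that one of the following holds.
\begin{enumerate}
\item The ring $T/c$ is regular.
\item There is an isomorphism $T/c^2\cong Q/c_0^2$ taking $c$ to $c_0$, where $Q$ is a polynomial or Laurent polynomial ring over a valuation ring $V$ and $0\neq c_0\in V$.
\end{enumerate}
Then $G(T/c)\simeq K(T\on c)\simeq KH(T\on c)$, and $G(T/c)\simeq G((T/c)[z])$.
\end{lemma}

\begin{proof}
In case (2), the ring $Q$ is coherent and its finitely presented modules are perfect \cite{Glaz}. So $T/c$ is coherent in both cases. We claim that every finitely presented $T/c$-module $M$ is perfect over $T$. This is clear in case (1). In case (2), comparing $\mathrm{Tor}_0$ and $\mathrm{Tor}_1$ gives natural equivalences of complexes of $T/c$-modules
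\begin{equation}\label{eq:tor}
M\otimes^L_TT/c\simeq\tau_{\leq1}(M\otimes^L_{T/c^2}T/c)\simeq M\otimes^L_QQ/c_0,
\end{equation}
where the truncation is homological. The right side is perfect over $T/c$, and hence over $T$. As a complex of $T$-modules, the left side is $M\oplus M[1]$. This proves the claim.

It follows that the perfect complexes over $T$ supported on $c=0$ carry a bounded $t$-structure. Its heart consists of the iterated extensions of finitely presented $T/c$-modules. The theorem of the heart \cite{Barwick} and d\'evissage \cite{Quillen} identify $G(T/c)$ with the connective cover of $K(T\on c)$.

The same argument applies after adjoining polynomial and Laurent variables, compatibly with flat pullback. In case (2) it also applies to $Q$. The ring $Q$ and its localizations are $K$-regular and have no negative $K$-groups \cite{KM}. So in both cases the groups $G_*$ of these extensions of $T/c$ are homotopy invariant and satisfy the fundamental theorem. By Bass's description of the negative $K$-groups, $K(T\on c)$ is connective and is unchanged by polynomial extensions. Hence it agrees with $KH(T\on c)$.
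\end{proof}

Let $i$ and $j$ be the inclusions of $Z$ and $X-Z$. Localization in stable motivic homotopy theory identifies $\Psi KH(X,Z)$ with the sections of $i^*j_*KGL$. So $KH^{\an}$ is a sheaf of ring spectra, and $E^{\an}$ is a module over it. On the link of a regular local ring $(R,\fm,k)$ we thus obtain a coefficient system
\[
\cH_n=\pi_nE^{\an},\qquad M_n=\pi_nE(k).
\]

\begin{proposition}\label{pr:quillenpure}
This coefficient system is pure.
\end{proposition}

\begin{proof}
For a discrete valuation ring with uniformizer $x$, the $i^*KGL$-module $i^!KGL$ is free on the boundary of $\{x\}$ \cite[Theorem 13.6.3]{CD}. By \eqref{eq:psi}, this gives (P3).

Let $X=\cM(A)$ be a line in $\cL_i$ with coordinate $y$, matched with $F[Y]$ with precision $u$. Let $V$ be the valuation ring of $F$. Inverting all elements of $A$ with unit reduction does not change $X$, so we assume that they are invertible. Let $T=A_1$. Then $\fm T=x_iT$, $A=T[1/x_i]$, and $X=\cL(T,x_i)$. The valuative dimension of $T$ is at most $\dim R$, since $T$ lies between the image of $R$ and a localization of it. So Proposition \ref{pr:link}(3) applies to $T$, $T/y$, and $T[1/y]$. Their links are $X$, its origin, and $X^\circ=X\cap\{|y|=1\}$.

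If $V$ is discrete, let $c\in T$ lift a uniformizer. Otherwise, choose $c_0\in V$ with $1<|c_0|^{-2}<u$, and let $c\in T$ correspond to $c_0$ in $\gr^v$ for $v=|c_0|^{-2}$. Since $c$ is invertible in $A$, we have $c^jT=A_{\|c\|^j}$. In both cases $T/c=\bar V[Y]$ for a quotient $\bar V$ of $V$, and in the second case $T/c^2=(\gr^vA)_1\cong V[Y]/c_0^2$. The ring $T/y$ embeds in $A/y$, so $c$ is a nonzerodivisor on it. Thus Lemma \ref{lm:devissage} applies to all three rings. Note that $c$ and $x_i$ generate the same radical ideal.

The composite
\[
G(\bar V)\xrightarrow{\simeq}G(\bar V[Y])\simeq KH(T\on c)\to KH(T/y\on c)\simeq G(\bar V)
\]
is the identity. Also $KH(T/c)\simeq KH(T/(c,y))$. By \eqref{eq:psi},
\begin{equation}\label{eq:line}
\Psi E(T,c)\simeq\Psi E(T/y,c).
\end{equation}
In the localization sequence $G(\bar V)\to G(\bar V[Y])\to G(\bar V[Y^{\pm1}])$, multiplication by $\{y\}$ followed by the boundary map is multiplication by the Koszul complex of $y$. This is derived restriction to $Y=0$, which is an equivalence. Together with the fundamental theorem for $KH(\bar V[Y^{\pm1}])$, this gives
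\begin{equation}\label{eq:circle}
(1,\{y\})\colon\Psi E(T,c)\oplus\Psi E(T,c)[1]\simeq\Psi E(T[1/y],c).
\end{equation}

By Corollary \ref{cor:slicing}(1), there are exact sequences
\[
0\to H^1(X,\cH_{n+1})\to\pi_n\Psi E(T,c)\to H^0(X,\cH_n)\to0.
\]
By \eqref{eq:line}, the middle group maps isomorphically to the stalk of $\cH_n$ at the origin. This map factors through the right-hand group. So the left-hand group vanishes, and (P1) holds. The groups $H^1(X^\circ,\cH_n)$ are quotients of the groups $H^1(X,\cH_n)$, so they vanish too. Hence $H^0(X^\circ,\cH_n)=\pi_n\Psi E(T[1/y],c)$, and (P2) follows from \eqref{eq:circle}.
\end{proof}

\subsection{$K$-theory of valuation rings}

We use two results in characteristic $p$. For a valuation ring $V$ of characteristic $p$, the map $K_n(V)\to K_n(\Frac V)$ is injective, both integrally and with coefficients in $\Z/p^r$ \cite[\S\S2--3]{KM}. For a field of characteristic $p$, the groups $K_n(-;\Z/p^r)$ are generated by symbols \cite{GeisserLevine}. Matchings transport these results to mixed characteristic. For related work on henselian valued fields, see \cite{Feld2}.

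\begin{proposition}\label{pr:valuation}
Let $V$ be a valuation ring with fraction field $F$, and suppose that $\alpha\in\pi_nE(V)$ vanishes in $\pi_nE(F)$.
\begin{enumerate}
\item The class $\alpha$ vanishes on every residue field of $V$.
\item If $V$ is henselian and $E=KH/m$, then $\alpha=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $m$ is a prime power. By continuity, we may assume that $V$ has finite rank.

(1) By induction on the rank, it suffices to treat the residue field $k$ of a valuation ring of rank one. By continuity again, we may take $F$ finitely generated. If $V$ is discrete, the claim holds because the composite $E(k)\to E(V)\to E(k)$ of transfer and restriction is zero. Along a flag of regular subschemes, it follows that a generically trivial class on any regular local ring vanishes on the residue field. This proves the claim in residue characteristic zero, by local uniformization \cite{Zariski}. It also proves it in equal characteristic $p$ when $m$ is prime to $p$, by inseparable local uniformization \cite{Temkin} and the invariance of $KH[1/p]$ under perfection \cite{EK}. The other cases in equal characteristic $p$ follow from \cite{KM}.

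There remains the case where $V$ has mixed characteristic and dense value group. By Corollary \ref{cor:slicing}(2), there are a valuation ring $V'$ of rank one and characteristic $p$, nonzero nonunits $c\in V$ and $c'\in V'$, and an isomorphism $V/c^2\cong V'/c'^2$ taking $c$ to $c'$. Lemma \ref{lm:devissage} gives
\begin{equation}\label{eq:tilt}
K(V\on c)\simeq G(V/c)\simeq K(V'\on c').
\end{equation}
By \eqref{eq:tor}, these equivalences commute with the maps to $K(V/c)$, and hence with the maps to $K(k)$. The claim says that $\pi_nE(V\on c)\to\pi_nE(k)$ is zero, so it follows from the claim for $V'$.

(2) First let $V$ have rank one. If $m$ is invertible in $k$, then $E(V)\simeq E(k)$ by rigidity \cite{Gabber}, and (1) applies. So let $m=p^r$ with $p=\operatorname{char}k$. The case of equal characteristic is in \cite{KM}, and the discrete case is in \cite{Gillet}. In the remaining case we use \eqref{eq:tilt}, and show that the boundary map $\partial\colon\pi_{q}E(F)\to\pi_{q-1}E(V\on c)$ is surjective for $q\geq1$.

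By the two results recalled above, $\pi_{q-1}E(V'\on c')$ is generated by the classes $\partial\{b'_1,\dots,b'_q\}$. Since the value group is dense, multilinearity lets us assume that $|c'|^{1/q}\leq|b'_i|\leq1$. Choose $b_i\in V$ corresponding to $b'_i$ modulo $c^2$, and put $b=b_1\cdots b_q$. Then $b$ divides $c$. Let $\Lambda=\Z[t_1,\dots,t_q]/(t_1\cdots t_q)$. The class $\partial\{b_1,\dots,b_q\}$ is the image of
\[
\partial\{t_1,\dots,t_q\}\in K_{q-1}(\Z[t_1,\dots,t_q]\on t_1\cdots t_q)=G_{q-1}(\Lambda)
\]
under $M\mapsto M\otimes^L_{\Z[t_1,\dots,t_q]}V\simeq M\otimes^L_\Lambda V/b$. This functor takes values in bounded complexes of coherent $V/c$-modules, and it depends only on the ring map $\Lambda\to V/b$. That map is the same for $V$ and $V'$. So \eqref{eq:tilt} takes $\partial\{b_1,\dots,b_q\}$ to $\partial\{b'_1,\dots,b'_q\}$, and $\partial$ is surjective.

For higher rank, let $\fp$ be the prime of height one. The map $\pi_{n+1}E(V_\fp)\to\pi_{n+1}E(k(\fp))$ is surjective, either by rigidity or because the target is generated by symbols. By excision, $\pi_nE(V)$ therefore embeds in $\pi_nE(V_\fp)\oplus\pi_nE(V/\fp)$. The first component of $\alpha$ vanishes by the case of rank one. The second vanishes by (1) and induction on the rank.
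\end{proof}

\subsection{The coniveau filtration as a filtration by cdh sheaves}

For the rest of this section, $\cK_n$ denotes the cdh homotopy sheaf $\pi_nE$, and $\cN_n\subset\cK_n$ is the subsheaf generated by the classes that vanish on all residue fields. By Lemma \ref{lm:nil} and Proposition \ref{pr:valuation}, the stalk $\cN_n(V)$ is the kernel of $\pi_nE(V)\to\pi_nE(\Frac V)$, and $\cN_n=0$ if $E=KH/m$. Using truncations of cdh sheaves, define
\[
\Fil^nE=\fib\bigl(\tau_{\geq n-1}E\to(\cK_{n-1}/\cN_{n-1})[n-1]\bigr),\qquad\cC_n=(\Fil^nE/\Fil^{n+1}E)[-n].
\]
Then $\Fil^nE=\tau_{\geq n}E$ on fields, and there is a fiber sequence
\begin{equation}\label{eq:twoterm}
\cK_n/\cN_n\to\cC_n\to\cN_{n-1}[-1].
\end{equation}

\begin{lemma}\label{lm:fil}
The sheaf $\Fil^nE$ is excisive. For a henselian valuation ring $V$ of rank one, the natural map identifies $\Psi\Fil^nE(V)$ with $\tau_{\geq n}\Psi E(V)$.
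\end{lemma}

\begin{proof}
For a henselian valuation ring $V$ with fraction field $F$, put $Q(V)=\cofib(E(V)\to E(F))$. The long exact homotopy sequences show that
\[
\cofib(\Fil^nE(V)\to\Fil^nE(F))\simeq\tau_{\geq n}Q(V).
\]
For a prime $\fp$, excision for $E$ gives a fiber sequence $Q(V/\fp)\to Q(V)\to Q(V_\fp)$. Its boundary map factors as
\[
\pi_nQ(V_\fp)\to\cN_{n-1}(V_\fp)\to\pi_{n-1}E(k(\fp))\to\pi_{n-1}Q(V/\fp),
\]
so it is zero by Proposition \ref{pr:valuation}(1). The sequence therefore remains a fiber sequence after applying $\tau_{\geq n}$. This says that the cofiber of $\Fil^nE(V)\to\Fil^nE(V_\fp)$ maps by an equivalence to $\tau_{\geq n}Q(V/\fp)$, which is excision.

If $V$ has rank one and residue field $k$, there is a fiber sequence $E(k)\to\Psi E(V)\to Q(V)$. Its boundary maps vanish for the same reason. The corresponding sequence for $\Fil^nE$ has outer terms $\tau_{\geq n}E(k)$ and $\tau_{\geq n}Q(V)$. The second claim follows.
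\end{proof}

\begin{theorem}\label{th:quillen}
Let $X$ be a regular scheme.
\begin{enumerate}
\item For $x\in X^{(c)}$, we have $(\Fil^nE)_x\simeq\tau_{\geq n-c}(E_x)$.
\item The sheaf $\cC_n$ is Cohen--Macaulay on $X$, and $\Cou(X,\cC_n)$ is the Gersten complex $\Cou(X,E[-n])$.
\item The cohomology of this Gersten complex is $H^*(\cC_n(X))$. For $E=KH/m$ it equals $H^*_{\cdh}(X,\cK_n)$. For $E=KH$ it fits into the long exact sequence of Theorem \ref{th:C}.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lm:fil}, the sheaf $\cC_n$ is excisive, and $\cC_n^{\an}=\pi_nE^{\an}$ on the link of each point $x\in X^{(c)}$ with $c\geq1$. Also $\cC_n(k(x))=\pi_nE(k(x))$. By \eqref{eq:psi} and Propositions \ref{pr:criterion} and \ref{pr:quillenpure}, the spectrum $(\cC_n)_x$ is concentrated in cohomological degree $c$. This is trivially true for $c=0$ as well.

Thus the $n$th graded piece of the filtration $(\Fil^\bullet E)_x$ of $E_x$ is concentrated in homotopical degree $n-c$. The connectivity of $(\Fil^nE)_x$ tends to infinity with $n$, since the cdh cohomological dimension is finite. Moreover, $(E/\Fil^nE)_x$ has no homotopy in degrees $\geq n$. These facts imply (1).

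By (1), the maps $E\leftarrow\Fil^nE\to\cC_n[n]$ induce isomorphisms on the groups $\pi_{n-c}(-)_x$ for all $x\in X^{(c)}$. So they induce isomorphisms of the corresponding Cousin complexes, which proves (2). Part (3) follows from \eqref{eq:CM}, \eqref{eq:twoterm}, and Proposition \ref{pr:valuation}(2).
\end{proof}

\section{Pullbacks and purity}

We end with the consequences announced in the introduction. For a regular scheme $X$, let $F^pK_q(X)$ be the subgroup of classes that vanish outside some closed subset of codimension at least $p$.

\begin{theorem}\label{th:coniveau}
For every regular scheme $X$, the subgroup $F^pK_q(X)$ is the image of $\pi_q\Fil^{p+q}KH(X)$. Consequently, $f^*F^pK_q(X)\subset F^pK_q(Y)$ for every morphism $f\colon Y\to X$ of regular schemes.
\end{theorem}

\begin{proof}
For a sheaf $\cF$, let $\cF^{(p)}(X)$ be the colimit of the spectra $\cF(X\on Z)$ over the closed subsets $Z$ of codimension at least $p$. It is a finite extension of sums of the $\cF_x$ with $x$ of codimension at least $p$. The cofiber of $\cF^{(p)}(X)\to\cF(X)$ is built in the same way from the points of codimension less than $p$.

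Take $\cF=\Fil^{p+q}KH$. By Theorem \ref{th:quillen}(1), that cofiber is $(q+1)$-connective. So every class in $\pi_q\cF(X)$ is supported in codimension at least $p$. Conversely, the same theorem gives $\pi_q(KH/\cF)^{(p)}(X)=0$. So every class in $F^pK_q(X)$ lifts to $\pi_q\cF(X)$. The last claim holds because $\cF$ is a presheaf on all schemes.
\end{proof}

\begin{corollary}\label{cor:purity}
Let $X$ be a regular excellent scheme.
\begin{enumerate}
\item The groups $H^i(\Ger(X,K^M_n))$ form a bigraded ring, which is contravariant for all morphisms of regular excellent schemes.
\item Suppose that $X$ is connected with function field $F$, and that $\alpha\in K^M_n(F)$ has trivial residues at all points of $X^{(1)}$. Then for every henselian valuation ring $V$ with a dominant morphism $\Spec V\to X$, the image of $\alpha$ in $K^M_n(\Frac V)$ is a sum of symbols in units of $V$.
\end{enumerate}
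\end{corollary}

\begin{proof}
Part (1) follows from Theorem \ref{th:milnor}, since $\cK^M_*$ is a sheaf of graded rings on all schemes. For $i=0$, the isomorphism in that theorem is restriction to the generic point. So $\alpha$ extends to a section of $\cK^M_n$ over $X$, and its germ at $V$ has the form required in (2).
\end{proof}

\end{document}
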